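\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\Le}{\leqslant}
\newcommand{\Ge}{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

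\title{Direct summands of flat vector bundles\\ and finitely presented algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We investigate direct summands of flat vector bundles, working with connections in one direction at a time. On a product of smooth projective curves, we prove that these summands are exactly the bundles with a holomorphic connection, and that all of them are flat if and only if at most one of the curves has genus greater than one. Thus flatness does not pass to direct summands in general, and a question of S.~Druel is answered for all products of curves. The failure is universal. Given any two curves of genus at least two and any finitely presented algebra $B$, we construct a direct summand $E$ of a flat bundle on their product such that $E^{\oplus n}$ is flat if and only if $B$ has an $n$-dimensional module. Consequently, no algorithm decides whether some multiple of a vector bundle on a fixed surface is flat. We also show that flatness descends neither along finite \'etale covers nor along extensions of the ground field.
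\end{abstract}

\section{Introduction}

A holomorphic vector bundle on a complex manifold is called flat if it admits a holomorphic connection with zero curvature, that is, if it comes from a representation of the fundamental group. By a theorem of Weil~\cite{Weil} (see also~\cite[Theorem~10]{Atiyah}), a vector bundle on a smooth projective curve is flat if and only if each of its direct summands has degree zero. In particular, on a curve, flatness can be tested on the indecomposable summands one by one. This paper is about what remains of Weil's theorem in higher dimension. The first thing to decide is the question of Druel~\cite[Question~2.9]{Druel}: when is a direct summand of a flat vector bundle flat? Here the decomposition is holomorphic and need not be compatible with any connection.

We first identify the bundles in question on a product of curves. A vector bundle on such a product is a direct summand of a flat bundle if and only if it has a connection along each factor separately (Theorem~\ref{thm:summand}). Hence this property is a linear condition, namely the vanishing of the Atiyah class, although its definition involves non-linear equations on a bundle of unspecified rank. We then prove that all these summands are flat if and only if at most one factor has genus at least two (Theorem~\ref{thm:dichotomy}).

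With two such factors, the behavior of flatness under direct sums is as complicated as the representation theory of arbitrary algebras. For every finitely presented associative algebra $B$, we construct vector bundles $E$ and $F$ on the product of the two curves such that $F$ and $E\oplus F$ are flat and
$$
E^{\oplus n}\ \text{is flat}\quad\Longleftrightarrow\quad B\ \text{has an $n$-dimensional module}
$$
(Theorem~\ref{thm:universal}). The surface does not depend on $B$. It follows that the set of all $n$ for which $E^{\oplus n}$ is flat can be any semigroup of positive integers (Example~\ref{ex:semigroup}), and that it is undecidable whether this set is empty (Theorem~\ref{thm:undecidable}). So no criterion of Weil's type, imposing a condition on each indecomposable summand, can hold on surfaces. Theorem~\ref{thm:universal} is a universality statement in the spirit of~\cite{Mnev,Vakil}, but its proof does not use those works.

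The earlier results on the problem come from a related question of Atiyah~\cite{Atiyah}, who asked whether a bundle with a holomorphic connection on a compact K\"ahler manifold is flat. A direct summand of a flat bundle has a holomorphic connection, so it is flat wherever Atiyah's question has a positive answer. This is the case for complex tori~\cite{Matsushima,Morimoto}, for certain manifolds whose tangent bundle has non-negative degree~\cite{Biswas96,Biswas98}, and for Calabi--Yau manifolds~\cite{BD}. Those results do not cover products of curves of genus at least two. On such a product, Theorem~\ref{thm:summand} says that Atiyah's question has a positive answer up to adding a direct summand, and Theorem~\ref{thm:universal} measures how much is lost when the summand is removed.

Our method is taken from the work of Gorchinskiy and Ovchinnikov~\cite{GO} on parameterized linear differential equations. They proved that isomonodromicity in each parameter separately implies isomonodromicity, provided that the field of parameters contains the solutions of enough linear differential equations~\cite[Theorem~6.3]{GO}. Their idea is to split the problem in two. The existence of a connection is a linear condition, which can be checked in each direction and is preserved by linear projections. The curvature lives in a finite-dimensional CDG-algebra in the sense of~\cite{Positselski} and is then removed one direction at a time. They also showed, using the Heisenberg group, that the second step can be obstructed by a product of two one-forms without primitives~\cite[Example~4.7]{GO}.

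We transfer both parts of this idea to projective varieties. In Theorem~\ref{thm:summand}, the induction runs over the factors of the product, and we enlarge the bundle where~\cite{GO} requires a large field. In Theorem~\ref{thm:universal}, we use a projective counterpart of the Heisenberg obstruction to impose arbitrary quadratic relations on the entries of a connection.

The plan of the paper is the following. Section~\ref{sec:prelim} fixes the notation and collects the properties of connections along a factor. Section~\ref{sec:summands} describes the direct summands of flat bundles on products. Section~\ref{sec:curves} introduces a class of bundles on a curve and a functorial invariant of their connections. Section~\ref{sec:algebras} contains the construction of $E$ and $F$, the proof of universality, and examples.

\section{Notation and preliminaries}\label{sec:prelim}

Throughout, $k$ is a field of characteristic zero. Varieties, and in particular curves, are smooth, projective, and geometrically connected over $k$. Bundles are vector bundles of finite rank. Bundles and connections are algebraic and defined over $k$; for $k=\C$, they are the same as the holomorphic ones. Algebras are associative and unital, and the zero algebra is allowed.

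A connection is not assumed to have zero curvature. A bundle is {\it flat} if it admits a connection with zero curvature. A morphism or a section is {\it horizontal} if it is compatible with the given connections. A coherent sheaf with a connection is locally free, because its Fitting ideals are stable under all derivations. For $k=\C$, a bundle with a connection has zero rational Chern classes~\cite{Atiyah}.

Suppose that $i:E\to G$ and $j:G\to E$ are morphisms with $j\circ i=\id_E$ and that $\nabla$ is a connection on $G$. Then
\begin{equation}\label{eq:projection}
(\id\otimes j)\circ\nabla\circ i
\end{equation}
is a connection on $E$ (compare with~\cite[Lemma~3.11]{GO}). It need not be flat when $\nabla$ is.

If $\nabla$ is a connection on a bundle $E$ over $X$ with curvature $h$, then the flat connections on $E$ are the sums $\nabla+a$ with
\begin{equation}\label{eq:CDG}
h+\nabla(a)+a\wedge a=0,\qquad a\in H^0\big(X,\Omega_X\otimes\mathcal End(E)\big)
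\end{equation}
(compare with~\cite[Lemma~3.6]{GO}). This is a finite system of equations of degree at most two over $k$.

Let $X=Y\times Z$, with projections $p_Y$ and $p_Z$, and put $W\boxtimes M:=p_Y^*W\otimes p_Z^*M$. A {\it $Y$-connection} on a bundle $E$ over $X$ is a map
$$
\nabla:E\to p_Y^*\Omega_Y\otimes E
$$
that satisfies the Leibniz rule for the differential along $Y$. Since $\Omega_X=p_Y^*\Omega_Y\oplus p_Z^*\Omega_Z$, a connection is the same as a pair of a $Y$-connection and a $Z$-connection (compare with~\cite[Proposition~3.3]{GO}). If the connection is flat, then these two commute.

\begin{lemma}\label{lem:partial}
Let $\nabla$ be a $Y$-connection on a bundle $E$ over $Y\times Z$.
\begin{enumerate}
\item\label{it:direct} For every bundle $M$ on $Z$ and every $i\Ge 0$, the sheaf $R^ip_{Y*}(E\otimes p_Z^*M)$ is a bundle with a connection. Horizontal morphisms in the argument $E$ and arbitrary morphisms in the argument $M$ induce horizontal maps. The coboundary maps of a short exact sequence of horizontal morphisms are horizontal.
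\item\label{it:line} If $E=W\boxtimes M$ with $M$ a line bundle, then $\nabla=D\otimes\id$ for a unique connection $D$ on $W$.
\item\label{it:sub} Let $S\subset E$ be a subbundle such that there are no non-zero morphisms from $S$ to $E/S$ on any fiber $\{y\}\times Z$. Then $\nabla$ preserves $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\nabla$ is linear over the functions on $Z$, so it induces a $Y$-connection on $E\otimes p_Z^*M$. Applying $R^ip_{Y*}$ and the projection formula gives~\eqref{it:direct}. For~\eqref{it:line}, take the connection on $W=p_{Y*}(E\otimes p_Z^*M^{-1})$. For~\eqref{it:sub}, the map $S\to p_Y^*\Omega_Y\otimes E/S$ induced by $\nabla$ is $\cO_X$-linear and vanishes on every fiber.
\end{proof}

\section{Direct summands of flat bundles on products}\label{sec:summands}

In this section, $k=\C$. We pass from connections along the separate factors of a product to a flat connection on a larger bundle. The main results are Theorems~\ref{thm:summand} and~\ref{thm:onecurve}. We will see in Section~\ref{sec:algebras} that the enlargement is necessary in general.

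\subsection{One direction at a time}

Besides curves, we allow one factor of the following kind.

\begin{definition}
A variety $Z$ is {\it $\Omega$-nonpositive} if, for some polarization, $\Omega_Z$ has no subsheaves of positive degree.
\end{definition}

This holds if the tangent bundle of $Z$ is globally generated, for example, if $Z$ is a point or a product of curves of genus at most one. The next statement is known: it combines~\cite[Theorem~A]{Biswas96} with~\cite[\S3]{Simpson}. We include the argument because we need the assertion about endomorphisms.

\begin{proposition}\label{prop:canonical}
Let $W$ be a bundle with a connection on an $\Omega$-nonpositive variety $Z$. Then $W$ has a flat connection for which all endomorphisms of $W$ are horizontal.
\end{proposition}
\begin{proof}
Let $W'\subset W$ be the maximal destabilizing subsheaf. All slopes of $\Omega_Z\otimes W/W'$ are smaller than the slope of $W'$, so the connection preserves $W'$. Hence $\deg W'=0$, and $W$ is semistable.

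A semistable bundle with zero Chern classes is an iterated extension of stable bundles with zero Chern classes~\cite[Theorem~2]{Simpson}, and these are unitary flat~\cite{UY}. Let $W_0$ be their direct sum, graded by the position in the filtration, with its unitary flat connection $\partial+\bar\partial$. Then $W\cong(W_0,\bar\partial+\beta)$, where $\beta=\sum_{j\Ge1}\beta_j$ is a $(0,1)$-form, $\beta_j$ takes values in the endomorphisms of degree $j$, and $\bar\partial\beta+\beta\wedge\beta=0$.

Suppose that $\partial\beta_i=0$ for all $i<j$. Then $\bar\partial\partial\beta_j=0$, so $\partial\beta_j=\partial\bar\partial u$ for some $u$ of degree $j$, by the $\partial\bar\partial$-lemma. The gauge transformation $\id+u$ replaces $\beta_j$ by $\beta_j-\bar\partial u$ and does not change $\beta_i$ for $i<j$. Thus we may assume that $\partial\beta=0$. Then $\partial+\bar\partial+\beta$ is a flat connection that induces the holomorphic structure of $W$.

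Let $f$ be a holomorphic endomorphism, so that $\bar\partial f+[\beta,f]=0$. Applying $\partial$, we get $\bar\partial\partial f+[\beta,\partial f]=0$. If $\partial f\ne0$, then its non-zero homogeneous component of lowest degree is a $\bar\partial$-closed and $\partial$-exact $(1,0)$-form. Such a form vanishes by the $\partial\bar\partial$-lemma. Hence $\partial f=0$, and $f$ is horizontal.
\end{proof}

Now let $C$ be a curve, $Y$ a variety, and $E$ a bundle on $C\times Y$ with a $C$-connection. Let $\widetilde C\to C$ be the universal cover, with group $\pi_1(C)$, and put $W:=E|_{\{c\}\times Y}$ for a point $c\in C$. Solutions of linear ordinary differential equations depend holomorphically on parameters. Therefore parallel transport identifies the pull-back of $E$ to $\widetilde C\times Y$ with the pull-back of $W$, and the deck transformations act through a homomorphism
$$
\rho:\pi_1(C)\to\Aut(W).
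$$
Let $\Lambda\subset\End(W)$ be the algebra spanned by the image of $\rho$. It is finite-dimensional because $Y$ is compact.

For a bundle $M$ on $Y$ with a left action of $\Lambda$, put
$$
\Phi(M):=\big(\widetilde C\times M\big)\big/\pi_1(C).
$$
This is a bundle on $C\times Y$, it is functorial in $M$, and $\Phi(W)=E$. Let $\cL$ be the bundle on $C$ associated with the action of $\pi_1(C)$ on $\Lambda$ by left multiplication. It is a right $\Lambda$-module, and
$$
\Phi(M)=p_C^*\cL\otimes_{\Lambda\otimes\cO}p_Y^*M.
$$
Finally, consider the coherent sheaf
$$
\Psi(E):=p_{Y*}\mathcal Hom(p_C^*\cL,E)
$$
on $Y$, with the left action of $\Lambda$ given by $(a\varphi)(l):=\varphi(la)$.

\begin{lemma}\label{lem:suspension}
In the above notation, the following holds.
\begin{enumerate}
\item\label{it:Phi} A flat connection on $M$ for which $\Lambda$ acts horizontally induces a flat connection on $\Phi(M)$, functorially in $M$.
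\item\label{it:Psi} A $Y$-connection on $E$ makes $\Psi(E)$ a bundle with a connection for which $\Lambda$ acts horizontally. In this case, $E$ is a direct summand of $\Phi(\Psi(E))$.
\end{enumerate}
\end{lemma}
\begin{proof}
In~\eqref{it:Phi}, the pull-back of the connection to $\widetilde C\times Y$ is flat and invariant under $\pi_1(C)$, so it descends.

The first assertion of~\eqref{it:Psi} follows from Lemma~\ref{lem:partial}\eqref{it:direct}, because $\Lambda$ acts on $\Psi(E)$ through endomorphisms of the bundle $\cL$ on $C$. For the second one, consider the morphisms
$$
i:W\to\Psi(E),\quad w\mapsto(l\mapsto l\otimes w),\qquad
j:\Phi(\Psi(E))\to E,\quad l\otimes\varphi\mapsto\varphi(l).
$$
The morphism $i$ is $\Lambda$-linear, and $j\circ\Phi(i)$ sends $l\otimes w$ to $l\otimes w$.
\end{proof}

The last step is the usual triangle identity for a pair of adjoint functors. The point of the lemma is that the $Y$-connection need not commute with the $C$-connection. The monodromy along $C$ may fail to be horizontal on $W$, but it is always horizontal on $\Psi(E)$.

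\begin{proposition}\label{prop:induction}
Let $X=C_1\times\ldots\times C_m\times Z$, where the $C_i$ are curves and $Z$ is $\Omega$-nonpositive. Let $E$ be a bundle on $X$ with a connection and with a horizontal action of an algebra $\Lambda_0$. Then there are a bundle $G$ with a flat connection and a horizontal action of $\Lambda_0$, and $\Lambda_0$-linear morphisms of bundles $E\to G\to E$ whose composition is the identity.
\end{proposition}
\begin{proof}
We argue by induction on $m$. For $m=0$, take $G=E$ with the connection from Proposition~\ref{prop:canonical}.

For $m\Ge1$, write $X=C\times Y$ with $C=C_1$, and apply the preceding construction to the two parts of the connection on $E$. The action of $\Lambda_0$ commutes with parallel transport along $C$. Hence it commutes with $\Lambda$ on $W$, and the identification $\Phi(W)=E$ is $\Lambda_0$-linear. The algebra $\Lambda_0$ also acts on $\Psi(E)$ through $E$. This action is horizontal and commutes with $\Lambda$, and the morphisms $i$ and $j$ are $\Lambda_0$-linear.

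By the inductive hypothesis for $Y$ and the algebra $\Lambda\otimes\Lambda_0$, the bundle $\Psi(E)$ is a $(\Lambda\otimes\Lambda_0)$-linear direct summand of a bundle $G'$ with a flat connection and a horizontal action of $\Lambda\otimes\Lambda_0$. By Lemma~\ref{lem:suspension}, the bundle $G:=\Phi(G')$ has the required properties.
\end{proof}

\subsection{Main results}

\begin{theorem}\label{thm:summand}
Let $X=C_1\times\ldots\times C_m\times Z$, where the $C_i$ are curves and $Z$ is $\Omega$-nonpositive, for example, a point. For a bundle $E$ on $X$, the following are equivalent:
\begin{enumerate}
\item\label{it:s1} $E$ is a direct summand of a flat bundle;
\item\label{it:s2} $E$ has a connection;
\item\label{it:s3} $E$ has a connection along each factor of $X$ separately.
\end{enumerate}
Conditions~\eqref{it:s1} and~\eqref{it:s2} are also equivalent on every variety that has such a product as a finite \'etale cover.
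\end{theorem}
\begin{proof}
We saw in Section~\ref{sec:prelim} that~\eqref{it:s2} is equivalent to~\eqref{it:s3} and follows from~\eqref{it:s1}. Proposition~\ref{prop:induction} with $\Lambda_0=\C$ shows that~\eqref{it:s2} implies~\eqref{it:s1}.

Let $f:X\to X_0$ be a finite \'etale cover and let $E$ be a bundle with a connection on $X_0$. Then $f^*E$ is a direct summand of a flat bundle $G$. The trace map makes $E$ a direct summand of $f_*f^*E$, and hence of the flat bundle $f_*G$.
\end{proof}

If there is only one curve, no enlargement is needed.

\begin{theorem}\label{thm:onecurve}
Let $C$ be a curve and let $Z$ be $\Omega$-nonpositive. Then every bundle with a connection on $C\times Z$ is flat.
\end{theorem}
\begin{proof}
We have $E=\Phi(W)$, and the bundle $W$ on $Z$ has a connection, being a restriction of $E$. Apply Proposition~\ref{prop:canonical} and Lemma~\ref{lem:suspension}\eqref{it:Phi}.
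\end{proof}

\section{Admissible bundles on a curve}\label{sec:curves}

This section prepares the proof of Theorem~\ref{thm:universal}. For a certain class of bundles on a curve, we attach to every connection a linear map, one block of which is forced to be the identity (Lemma~\ref{lem:symbol}). The other blocks will give the generators of an algebra, and the forced block will give its unit.

Let $C$ be a curve of genus $g\Ge2$ over $k$. Suppose that we are given a line bundle $L$ of degree $g-1$ such that $H^0(C,L)$ is one-dimensional, with a basis $s$. Put $L^-:=L\otimes\Omega_C^{-1}$, which has degree $1-g$. Since $\Ext^1(L^-,L)=H^1(C,\Omega_C)=k$, there is a non-split extension
$$
0\to L\to H\to L^-\to 0.
$$
Up to a twist, this is the bundle associated with projective structures on $C$~\cite{Gunning}. It is geometrically indecomposable of degree zero. By Weil's theorem, its Atiyah class vanishes, so we can fix a connection $\nabla_H$ on $H$.

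Since $\deg L\ne0$, the connection $\nabla_H$ does not preserve $L$. Hence the induced map $L\to\Omega_C\otimes L^-=L$ is a non-zero scalar. We rescale the projection $H\to L^-$ so that this scalar is $1$. Note that $H^0(C,H)=k\cdot s$.

\begin{definition}\label{def:admissible}
A line bundle $T$ of degree zero on $C$ is {\it generic} if $\Hom(T,L)=0$. An {\it admissible bundle} is a bundle $W$ together with an exact sequence
$$
0\to W^t\to W\to\overline W\to 0,\qquad \overline W=(H\otimes M)\oplus(\cO_C\otimes M'),
$$
where $W^t$ is a direct sum of generic line bundles and $M$, $M'$ are finite-dimensional vector spaces. We put
$$
M(W):=M,\qquad\Gamma(W):=H^0\big(C,\overline W\big)=(s\otimes M)\oplus M',
$$
and denote the natural projection by $\pi_W:W\to L^-\otimes M$. The {\it standard connection} on $\overline W$ is the one given by $\nabla_H$ and the trivial connection on $\cO_C$.
\end{definition}

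A generic line bundle $T$ is non-trivial, because $s\ne0$. By the definition and by comparing degrees, we obtain
\begin{equation}\label{eq:homs}
\begin{gathered}
\Hom(T,L)=\Hom(T,\cO_C)=\Hom(T,L^-)=\Hom(T,H)=0,\\
\Hom(L,L^-)=\Hom(\cO_C,L^-)=0.
\end{gathered}
\end{equation}
Let $f:W_1\to W_2$ be any morphism of bundles between admissible bundles. By~\eqref{eq:homs}, it sends $W_1^t$ to $W_2^t$ and $\Ker\pi_{W_1}$ to $\Ker\pi_{W_2}$. Thus it induces linear maps $\Gamma(f)$ and $M(f)$.

\begin{lemma}\label{lem:lift}
Let $W$ be an admissible bundle. Any pair of connections on $W^t$ and $\overline W$ is induced by a connection on $W$ that preserves $W^t$.
\end{lemma}
\begin{proof}
Such connections exist locally and form a torsor under $\Omega_C\otimes\overline W^{\vee}\otimes W^t$. The first cohomology group of this bundle is dual to $\Hom\big(W^t,\overline W\big)$, which is zero by~\eqref{eq:homs}.
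\end{proof}

The bundle $W^t$ always has a connection, since it is a sum of line bundles of degree zero.

Let $D$ be an arbitrary connection on an admissible bundle $W$; it need not preserve $W^t$. The map
$$
(\id\otimes\pi_W)\circ D:\Ker\pi_W\to\Omega_C\otimes L^-\otimes M=L\otimes M
$$
is $\cO_C$-linear and vanishes on $W^t$ by~\eqref{eq:homs}. All global sections of $\overline W$ lie in $(\Ker\pi_W)/W^t$. Passing to global sections and using the basis $s$ of $H^0(C,L)$, we obtain a linear map
$$
\sigma_D:\Gamma(W)\to M(W).
$$

\begin{lemma}\label{lem:symbol}
The maps $\sigma_D$ have the following properties.
\begin{enumerate}
\item\label{it:unit} For every connection $D$ and every $m\in M(W)$, we have $\sigma_D(s\otimes m)=m$.
\item\label{it:funct} If $f:(W_1,D_1)\to(W_2,D_2)$ is horizontal, then $M(f)\circ\sigma_{D_1}=\sigma_{D_2}\circ\Gamma(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
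Assertion~\eqref{it:funct} follows from the construction. To prove~\eqref{it:unit}, use Lemma~\ref{lem:lift} to lift the standard connection to a connection $D_0$ on $W$. The formula holds for $D_0$ by our normalization of the projection $H\to L^-$. The difference
$$
(\id\otimes\pi_W)\circ(D-D_0):W\to L\otimes M
$$
is $\cO_C$-linear on the whole of $W$, and it factors through $\overline W$ by~\eqref{eq:homs}. Every morphism $H\to L$ vanishes on $L$, since otherwise it would split the extension defining $H$. Therefore the difference vanishes on $L\otimes M\subset\overline W$.
\end{proof}

\begin{lemma}\label{lem:class}
For every generic line bundle $T$, there is $\varepsilon\in\Ext^1(H,T)$ whose pull-back $s^*\varepsilon\in H^1(C,T)$ along $s:\cO_C\to H$ is non-zero.
\end{lemma}
\begin{proof}
The morphism of sheaves $s$ is injective, and $\Ext^2$ vanishes for coherent sheaves on a curve. Hence $s^*$ is surjective. Its target has dimension $g-1>0$.
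\end{proof}

\section{Bundles associated with finitely presented algebras}\label{sec:algebras}

In this section, we encode an algebra in a bundle on a product of two curves. The main results are Theorems~\ref{thm:universal}, \ref{thm:dichotomy}, and~\ref{thm:undecidable}. Their consequences for direct sums and for descent are illustrated in Section~\ref{sec:examples}.

\begin{definition}
A curve of genus $g\Ge2$ over $k$ is {\it suitable} if it has a line bundle $L$ as in Section~\ref{sec:curves} for which there are infinitely many pairwise non-isomorphic generic line bundles.
\end{definition}

\begin{example}\label{ex:suitable}
\hspace{0cm}
\begin{enumerate}
\item Over $\C$, every curve of genus $g\Ge2$ is suitable. Take $L=\cO_C(c_1+\ldots+c_{g-1})$ for general points $c_i$. The non-generic line bundles form a translate of the theta divisor in the Jacobian. In particular, there are infinitely many generic line bundles of finite order.
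\item\label{it:Q} The curve of genus two given by
$$
y^2=x(x-1)(x-2)(x-5)(x-6)
$$
is suitable over $\Q$, with $L=\cO_C(\infty)$. Indeed, its Jacobian has Mordell--Weil rank one~\cite{GG}. The non-generic line bundles are $\cO_C(\infty-c)$ with $c\in C(\Q)$, and $C(\Q)$ is finite~\cite{Faltings}.
\end{enumerate}
\end{example}

Fix suitable curves $C$ and $C'$ over $k$. Put $X:=C\times C'$ and let $p:X\to C$ be the projection. The objects of Section~\ref{sec:curves} on $C'$ are denoted by $L'$, $s'$, $H'$, and so on.

\subsection{The construction}\label{sec:construction}

Let $P$ and $Q$ be admissible bundles on $C$ and $C'$, respectively. Define a bundle $U=U(P,Q)$ on $X$ by the exact sequence
\begin{equation}\label{eq:U}
0\to U\to\big(P\boxtimes\overline Q\big)\oplus\big(\overline P\boxtimes Q\big)\to\overline P\boxtimes\overline Q\to0,\qquad(u,u')\mapsto\bar u'-\bar u,
\end{equation}
where a bar over a section denotes its image in $\overline P\boxtimes\overline Q$. Let
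$$
\delta:\Gamma(P)\otimes\Gamma(Q)\to H^1(X,U)
$$
be the coboundary map. Given a finite-dimensional vector space $R$ and a linear map $r:R\to\Gamma(P)\otimes\Gamma(Q)$, put
$$
E(P,Q,r):=\Big\{(u,u',\xi)\in\big(P\boxtimes\overline Q\big)\oplus\big(\overline P\boxtimes Q\big)\oplus(R\otimes\cO_X)\ \Big|\ \bar u'=\bar u+r(\xi)\Big\}.
$$
This is the extension of $R\otimes\cO_X$ by $U$ with class $\delta\circ r$.

\begin{lemma}\label{lem:criterion}
Suppose that there are connections on $\overline P$ and $\overline Q$ whose spaces of horizontal global sections $\Gamma^h(P)$ and $\Gamma^h(Q)$ satisfy
$$
r(R)\subset\Gamma^h(P)\otimes\Gamma(Q)+\Gamma(P)\otimes\Gamma^h(Q).
$$
Then $E(P,Q,r)$ is flat.
\end{lemma}
\begin{proof}
Lift the connections to $P$ and $Q$ by Lemma~\ref{lem:lift}. An external product of connections on two curves is flat, and the second map in~\eqref{eq:U} is horizontal. This gives a flat connection on $U$.

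Call a class in $H^1(X,U)$ flat if it is represented by an extension of the trivial connection on $\cO_X$ by $U$ in the category of bundles with flat connections. The flat classes form a vector subspace. So it is enough to show that $\delta(v\otimes w)$ is flat when $v$ or $w$ is horizontal. By symmetry, assume that $w$ is horizontal.

The map $u\mapsto(-u\otimes w,0)$ defines a horizontal morphism from the sequence
$$
0\to p^*P^t\to p^*P\to p^*\overline P\to0
$$
to the sequence~\eqref{eq:U}, and this morphism sends $v$ to $v\otimes w$. Thus $\delta(v\otimes w)$ is obtained from the coboundary of $v$ in $H^1(C,P^t)$ by the pull-back to $X$ and the push-out along a horizontal morphism $p^*P^t\to U$. This coboundary is the class of an extension of $\cO_C$ by $P^t$. By Lemma~\ref{lem:lift}, the extension has a connection compatible with the given one on $P^t$ and the trivial one on $\cO_C$. It is flat because $C$ is a curve.
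\end{proof}

\begin{remark}
The following motivation is not used in the proofs. One has $U\cong(P\boxtimes Q)/(P^t\boxtimes Q^t)$. The image of $\delta(v\otimes w)$ in $H^2(X,P^t\boxtimes Q^t)$ is, up to sign, the product of the coboundaries of $v$ and $w$ on the two curves. It plays the role of the form $dt_1/t_1\wedge dt_2/t_2$ in the Heisenberg example~\cite[Example~4.7]{GO}.
\end{remark}

Now let $B$ be a finitely presented algebra over $k$. Introducing new generators for subwords, we can present $B$ by generators $z_1,\ldots,z_d$ and finitely many relations of degree at most two. Put $z_0:=1$ and let $V$ be a vector space with a basis $e_0,\ldots,e_d$. Write each relation in the form
\begin{equation}\label{eq:relations}
\sum_{i,j=0}^d r_{ij}\,z_jz_i=0,\qquad r_{ij}\in k.
\end{equation}
Let $R\subset V\otimes V$ be spanned by the corresponding tensors $\sum r_{ij}\,e_i\otimes e_j$ and by the tensors
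\begin{equation}\label{eq:diagonal}
e_i\otimes e_0-e_0\otimes e_i,\qquad 1\Le i\Le d.
\end{equation}
For the tensors~\eqref{eq:diagonal}, the relation~\eqref{eq:relations} is trivial. Hence $B$ is defined by the relations~\eqref{eq:relations} for all elements of $R$. Put
$$
A:=H\oplus\cO_C^{\oplus d},\qquad A':=H'\oplus\cO_{C'}^{\oplus d}.
$$
We identify the spaces of global sections of $A$ and $A'$ with $V$. The vector $e_0$ corresponds to $s$ and to $s'$, and $e_1,\ldots,e_d$ correspond to the unit sections of the trivial summands.

On $C$, choose a generic line bundle $T$ and a class $\varepsilon$ as in Lemma~\ref{lem:class}. Let $\widetilde H$ be the extension of $H$ by $T$ with class $\varepsilon$, and let $\widetilde\cO$ be the extension of $\cO_C$ by $T$ with class $s^*\varepsilon$. The section $s$ lifts to a morphism $\tilde s:\widetilde\cO\to\widetilde H$. Put
$$
P:=\widetilde H\oplus\widetilde\cO^{\oplus d}.
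$$
This is an admissible bundle with $\overline P=A$. Since $H^0(C,T)=0$ and $s^*\varepsilon\ne0$, we have
\begin{equation}\label{eq:nosections}
H^0(C,P)=0.
\end{equation}

On $C'$, choose pairwise non-isomorphic generic line bundles $T_0,\ldots,T_{d+1}$ and classes $\varepsilon_l\in\Ext^1(H',T_l)$ with $\eta_l:=s'^*\varepsilon_l\ne0$. Let $\mu_0,\ldots,\mu_d$ be the basis of $V^\vee$ dual to $e_0,\ldots,e_d$, and put $\mu_{d+1}:=\mu_0+\ldots+\mu_d$. Define morphisms
$$
\hat\mu_l:A'\to H',\qquad(h,f_1,\ldots,f_d)\mapsto\mu_l(e_0)\,h+\sum_{i=1}^d\mu_l(e_i)f_i\,s'.
$$
Let $Q$ be the extension of $A'$ by $Q^t:=T_0\oplus\ldots\oplus T_{d+1}$ whose class has the components $\hat\mu_l^*\varepsilon_l$. It is admissible, with $\overline Q=A'$, and its coboundary map is
\begin{equation}\label{eq:coboundary}
V\to\bigoplus_{l=0}^{d+1}H^1(C',T_l),\qquad v\mapsto\big(\mu_l(v)\,\eta_l\big)_l.
\end{equation}

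Finally, let $r:R\to V\otimes V=\Gamma(P)\otimes\Gamma(Q)$ be the inclusion and put
$$
E:=E(P,Q,r),\qquad F:=p^*P.
$$
The ranks of $E$ and $F$ are $(d+2)(3d+5)+\dim R$ and $2d+3$, respectively.

\subsection{Existence of flat connections}

Let $V^+\subset V$ be the span of $e_1,\ldots,e_d$. Its elements are horizontal for the standard connections on $A$ and $A'$.

\begin{proposition}\label{prop:stable}
The bundles $F$ and $E\oplus F$ are flat.
\end{proposition}
\begin{proof}
The bundle $P$ has a connection by Lemma~\ref{lem:lift}, so $F$ is flat. Consider the admissible bundle $Q_1:=Q\oplus\cO_{C'}$, and let $e\in\Gamma(Q_1)$ be the unit section of the new summand. The definition gives
$$
E(P,Q_1,r)\cong E\oplus F.
$$
Since $e$ lifts to a global section of $Q_1$, we have $\delta(v\otimes e)=0$ for all $v\in\Gamma(P)$. Define $\iota:V\to\Gamma(Q_1)$ by $\iota(e_0):=e_0+e$ and $\iota(e_j):=e_j$ for $j\Ge1$. Then $r$ and $(\id\otimes\iota)\circ r$ define the same extension class, so
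$$
E\oplus F\cong E\big(P,Q_1,(\id\otimes\iota)\circ r\big).
$$
The bundle $\overline Q_1$ is the direct sum of $H'$ and the trivial bundle $\iota(V)\otimes\cO_{C'}$. Hence it has a connection for which $\iota(V)$ is horizontal, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\begin{proposition}\label{prop:sufficient}
If $N$ is a finite-dimensional $B$-module, then $E\otimes_kN$ is flat.
\end{proposition}
\begin{proof}
Define $z:V\otimes N\to N$ by $z(e_i\otimes\nu):=z_i\nu$. Let $\gamma$ be the automorphism of $A\otimes N$ that is the identity on $H\otimes N$ and satisfies
$$
\gamma(e_i\otimes\nu)=e_i\otimes\nu+s\otimes z_i\nu,\qquad 1\Le i\Le d.
$$
Define an automorphism $\gamma'$ of $A'\otimes N$ in the same way. On global sections, both satisfy
\begin{equation}\label{eq:gamma}
\gamma(w)=\gamma'(w)\equiv e_0\otimes z(w)\pmod{V^+\otimes N},\qquad w\in V\otimes N.
\end{equation}

We have $E\otimes N=E(P\otimes N,Q,r\otimes\id_N)$. Using $\tilde s$, we lift $\gamma$ to an automorphism of $P\otimes N$. Therefore
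$$
E\otimes N\cong E(P\otimes N,Q,r_1),
$$
where $r_1:R\otimes N\to V\otimes V\otimes N$ is obtained from $r\otimes\id_N$ by applying $\gamma$ to the first and third tensor factors. By~\eqref{eq:gamma}, for $\xi=\sum r_{ij}\,e_i\otimes e_j\in R$ and $\nu\in N$, we have
$$
r_1(\xi\otimes\nu)\equiv e_0\otimes w\pmod{V^+\otimes V\otimes N},\qquad\text{where}\quad w:=\sum_{i,j}r_{ij}\,e_j\otimes z_i\nu.
$$

Now move the factor $N$ to the second curve: by definition,
$$
E(P\otimes N,Q,r_1)=E(P,Q\otimes N,r_1).
$$
Equip $A$ with the standard connection. Equip $A'\otimes N$ with the pull-back of the standard connection by $\gamma'$. By~\eqref{eq:gamma}, all elements of $\Ker z$ are horizontal for the latter. The relations~\eqref{eq:relations} give
$$
z(w)=\sum_{i,j}r_{ij}\,z_jz_i\nu=0.
$$
Thus $r_1$ satisfies the hypothesis of Lemma~\ref{lem:criterion}.
\end{proof}

\subsection{Recovering a module from a flat connection}

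In the converse statement, the flat connection is not assumed to respect any of the subbundles above. We allow an extra summand, which is needed only in Example~\ref{ex:etale}.

\begin{proposition}\label{prop:necessary}
Let $N$ be a finite-dimensional vector space and let $W$ be a bundle on $C$, possibly zero. Let $T_\infty$ be a generic line bundle on $C'$ that is not isomorphic to any of $T_0,\ldots,T_{d+1}$. If the bundle
$$
G:=(E\otimes_kN)\oplus(W\boxtimes T_\infty)
$$
is flat, then $N$ has a structure of a $B$-module.
\end{proposition}
\begin{proof}
A flat connection on $G$ gives a $C$-connection $\nabla$ and a $C'$-connection $\nabla'$ that commute. Write $P_N:=P\otimes N$, and define $A_N$ and $R_N$ similarly. The projection $(u,u',\xi)\mapsto(u,\xi)$ gives an exact sequence
\begin{equation}\label{eq:G}
0\to G^t\to G\to\overline G\to0,
\end{equation}
where
$$
G^t=(A_N\boxtimes Q^t)\oplus(W\boxtimes T_\infty),\qquad\overline G=(P_N\boxtimes A')\oplus(R_N\otimes\cO_X).
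$$
On each curve $\{c\}\times C'$, this sequence makes $G$ an admissible bundle. Let $G^0$ be the kernel of the natural projection $\pi:G\to P_N\boxtimes L'^-$.

By~\eqref{eq:homs} and Lemma~\ref{lem:partial}\eqref{it:sub}, the $C$-connection $\nabla$ preserves $G^0$, the subbundle $W\boxtimes T_\infty$, and each subbundle $A_N\boxtimes T_l$. Here we use that the line bundles $T_0,\ldots,T_{d+1},T_\infty$ are pairwise non-isomorphic of degree zero. By Lemma~\ref{lem:partial}\eqref{it:line}, it is given on $A_N\boxtimes T_l$ by a connection $D_l$ on $A_N$, and on $G/G^0$ by a connection $D_-$ on $P_N$. By Lemma~\ref{lem:partial}\eqref{it:direct}, it also induces a connection $D$ on
$$
\cG:=p_*\overline G=(P_N\otimes V)\oplus(R_N\otimes\cO_C).
$$
The bundle $\cG$ on $C$ is admissible, with $M(\cG)=N\otimes V$. We construct two horizontal morphisms out of $\cG$ and then compare them.

The first morphism comes from the coboundary map of~\eqref{eq:G}. Consider the surjection
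$$
\varphi:\cG\to A_N\otimes V,\qquad(u,\xi)\mapsto\bar u+(r\otimes\id_N)(\xi),
$$
and put $\varphi_l:=(\id\otimes\mu_l)\circ\varphi:\cG\to A_N$. Apart from the split summand $W\boxtimes T_\infty$, the extension~\eqref{eq:G} is the pull-back of $A_N\boxtimes Q$ along the morphism $\overline G\to A_N\boxtimes A'$ given by the same formula as $\varphi$. By~\eqref{eq:coboundary}, the component
$$
\cG\to R^1p_*(A_N\boxtimes T_l)=A_N\otimes H^1(C',T_l)
$$
of the coboundary map is therefore $\varphi_l\otimes\eta_l$. This map is horizontal and $\eta_l\ne0$. Hence $D_l\circ\varphi_l=\varphi_l\circ D$ for $0\Le l\Le d+1$. Since $\varphi_{d+1}=\varphi_0+\ldots+\varphi_d$, we get
$$
\sum_{l=0}^d(D_{d+1}-D_l)\circ\varphi_l=0.
$$
As $\varphi=(\varphi_0,\ldots,\varphi_d)$ is surjective, all the $D_l$ are equal to a single connection $D_A$. Thus
$$
\varphi:(\cG,D)\to(A_N\otimes V,\,D_A\otimes\id)
$$
is horizontal.

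The second morphism comes from $\nabla'$. Consider the $\cO_X$-linear map
$$
(\id\otimes\pi)\circ\nabla':G^0\to P_N\boxtimes(\Omega_{C'}\otimes L'^-)=P_N\boxtimes L'.
$$
It is horizontal with respect to $\nabla$ and $D_-\otimes\id$, because $\nabla'$ commutes with $\nabla$. This is the only place where flatness is used. The map vanishes on $G^t$ by~\eqref{eq:homs}. Also, $p_*(G^0/G^t)=p_*\overline G$, because $H^0(C',L'^-)=0$. Applying $p_*$ and using $H^0(C',L')=k\cdot s'$, we obtain a horizontal morphism
$$
\psi:(\cG,D)\to(P_N,D_-).
$$
The fiber of $\psi$ at a point $c\in C$ is the map $\sigma$ of Section~\ref{sec:curves} for the restriction of $(G,\nabla')$ to $\{c\}\times C'$. By Lemma~\ref{lem:symbol}\eqref{it:unit}, the morphism $\psi$ is the identity on the summand $P_N\otimes e_0$. By~\eqref{eq:nosections}, it vanishes on the summand $R_N\otimes\cO_C$.

Now we work on $C$. Define endomorphisms $x_i$ and $y_j$ of $N$, for $0\Le i,j\Le d$, by
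$$
x_i\nu:=\sigma_{D_A}(e_i\otimes\nu),\qquad y_j\nu:=M(\psi)(\nu\otimes e_j).
$$
We have $x_0=\id$ by Lemma~\ref{lem:symbol}\eqref{it:unit}, and $y_0=\id$ by the previous paragraph. Take $\xi=\sum r_{ij}\,e_i\otimes e_j\in R$ and $\nu\in N$, and regard $\xi\otimes\nu$ as an element of $R_N\subset\Gamma(\cG)$. The map $M(\varphi)$ is the identity of $N\otimes V$. So Lemma~\ref{lem:symbol}\eqref{it:funct} for $\varphi$ gives
$$
\sigma_D(\xi\otimes\nu)=\sum_{i,j}r_{ij}\,x_i\nu\otimes e_j.
$$
On the other hand, $\Gamma(\psi)(\xi\otimes\nu)=0$. So Lemma~\ref{lem:symbol}\eqref{it:funct} for $\psi$ shows that $M(\psi)$ annihilates this vector. Therefore
$$
\sum_{i,j}r_{ij}\,y_jx_i=0
$$
for every $\xi\in R$. For the tensors~\eqref{eq:diagonal}, this says that $x_i=y_i$. Hence $x_1,\ldots,x_d$ satisfy the relations~\eqref{eq:relations}.
\end{proof}

\subsection{Main results}

The construction of $E$ and $F$ commutes with extensions of the ground field. Thus Propositions~\ref{prop:stable}, \ref{prop:sufficient}, and~\ref{prop:necessary} together give the following theorem.

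\begin{theorem}\label{thm:universal}
Let $C$ and $C'$ be suitable curves over $k$, for example, any two complex curves of genus at least two. For every finitely presented $k$-algebra $B$, there are bundles $E$ and $F$ on $C\times C'$ such that:
\begin{enumerate}
\item $F$ and $E\oplus F$ are flat;
\item for every field extension $k\subset K$ and every $n\Ge1$, the bundle $E_K^{\oplus n}$ has a flat connection over $K$ if and only if $K\otimes_kB$ has a module of dimension $n$ over $K$.
\end{enumerate}
\end{theorem}

We can now answer~\cite[Question~2.9]{Druel} for all products of curves.

\begin{theorem}\label{thm:dichotomy}
Let $X=C_1\times\ldots\times C_m$ be a product of complex curves. Every direct summand of a flat bundle on $X$ is flat if and only if at most one of the curves $C_i$ has genus at least two.
\end{theorem}
\begin{proof}
A product of curves of genus at most one is $\Omega$-nonpositive. So the condition is sufficient by~\eqref{eq:projection} and Theorem~\ref{thm:onecurve}.

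Suppose that $C_1$ and $C_2$ have genus at least two. Theorem~\ref{thm:universal} for the zero algebra gives a non-flat direct summand $E$ of a flat bundle on $C_1\times C_2$. The pull-back of $E$ to $X$ is a direct summand of a flat bundle. It is not flat, because its restriction to a slice $C_1\times C_2\times\{\mathrm{pt}\}$ is $E$.
\end{proof}

By~\eqref{eq:CDG} and elimination theory, one can decide whether a given bundle defined over $\Q$ is flat over $\C$. On a curve, Weil's theorem shows that this also decides whether some multiple of the bundle is flat. On surfaces, the second problem is unsolvable. Below, a bundle is given by transition matrices on an affine cover.

\begin{theorem}\label{thm:undecidable}
Let $C$ be the curve over $\Q$ from Example~\ref{ex:suitable}\eqref{it:Q}. There is no algorithm that, given a bundle $E$ on $C\times C$, decides whether $E_\C^{\oplus n}$ is flat for some $n\Ge1$. This remains true if $E$ is known to be a direct summand of a flat bundle.
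\end{theorem}
\begin{proof}
Bridson and Wilton~\cite[Theorem~A]{BW} proved that no algorithm decides whether a finitely presented group has a non-trivial finite quotient. Let $\Pi$ be a finitely presented group with generators $g_1,\ldots,g_m$. Let $B$ be the algebra obtained from $\Q[\Pi]$ by adjoining non-commuting generators $w_1,\ldots,w_m$ subject to the relation
$$
\sum_{i=1}^m(g_i-1)w_i=1.
$$

Suppose that $\Pi$ has a non-trivial finite quotient, and let $N$ be a non-trivial irreducible complex representation of this quotient. Then $\sum_i(g_i-1)N=N$, so $N$ extends to a module over $\C\otimes B$. Conversely, $\Pi$ acts non-trivially on every non-zero finite-dimensional module over $\C\otimes B$. Finitely generated linear groups are residually finite by Mal'cev's theorem, so $\Pi$ then has a non-trivial finite quotient.

The construction in Section~\ref{sec:construction} is effective. The line bundles $T_l$ can be found among the multiples of a fixed point of infinite order on the Jacobian. The remaining steps are computations of cohomology groups, extensions, and kernels. By Theorem~\ref{thm:universal}, an algorithm as in the statement would thus contradict~\cite{BW}.
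\end{proof}

\subsection{Examples}\label{sec:examples}

In the first three examples, $k=\C$ and the curves $C$ and $C'$ are arbitrary of genus at least two.

\begin{example}\label{ex:zero}
Present the zero algebra with no generators and the relation $1=0$. Then $d=0$ and $R$ is spanned by $e_0\otimes e_0$. The bundles $E$ and $F$ have ranks $11$ and $3$. Both $F$ and $E\oplus F$ are flat, but no $E^{\oplus n}$ with $n\Ge1$ is flat. Thus a direct summand of a flat bundle need not be flat even if its complement is flat.
\end{example}

\begin{example}\label{ex:semigroup}
For any bundle $E$, the set
$$
S(E):=\big\{n\Ge1\ \big|\ E^{\oplus n}\ \text{is flat}\big\}
$$
is closed under addition. There is no other restriction on this set. Indeed, a set $S$ of positive integers that is closed under addition is generated by finitely many elements $n_1,\ldots,n_q$. For
$$
B=\Mat_{n_1}(\C)\times\ldots\times\Mat_{n_q}(\C),
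$$
Theorem~\ref{thm:universal} gives $S(E)=S$. For instance, if $B=\Mat_2(\C)$, then $E^{\oplus n}$ is flat exactly for even $n$. The bundles $E$ and $E^{\oplus2}$ have the same indecomposable summands, and only the second one is flat.
\end{example}

The existence of a connection descends along finite \'etale covers and along field extensions, by a linear projection. The last two examples show that flatness does not.

\begin{example}\label{ex:etale}
Let $E$ and $P$ be as in Example~\ref{ex:zero}. Choose a generic line bundle $T_\infty$ of finite order on $C'$ that is not isomorphic to $T_0$ or $T_1$. By Proposition~\ref{prop:necessary}, the bundle
$$
E\oplus(P\boxtimes T_\infty)
$$
is not flat. On the cyclic \'etale cover of $C\times C'$ that trivializes $T_\infty$, it becomes isomorphic to the pull-back of $E\oplus F$, which is flat.
\end{example}

\begin{example}
Let $k=\Q$, let $C=C'$ be the curve from Example~\ref{ex:suitable}\eqref{it:Q}, and let $B$ be a finitely generated commutative algebra. Then $E_K$ is flat over $K$ if and only if $\Spec B$ has a $K$-point. For $B=\Q[z]/(z^2+1)$, we obtain a bundle that has a connection over $\Q$ and a flat connection over $\C$, but no flat connection over $\R$. This is in contrast with the descent statement~\cite[Proposition~3.12]{GO} for differential categories. Together with~\eqref{eq:CDG}, the example also shows that deciding whether a bundle on this fixed surface has a flat connection over $\Q$ is equivalent to Hilbert's tenth problem over $\Q$.
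\end{example}

\end{document}
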